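\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\z}{\zeta}
\newcommand{\p}{\partial}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}

\title[KdV with rough almost periodic data]{Global well-posedness of the KdV equation with rough quasi periodic and almost periodic initial data}
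\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Korteweg--de Vries equation is globally well-posed, with analytic flow map, for real data of any size in the quasi periodic spaces $G^{\si,-1/2}$ in which Tsugawa obtained local solutions. No Diophantine condition is imposed, and for two or more frequencies our range of $\si$ is optimal. The result is a case of a theorem for almost periodic distributions with arbitrary frequencies. That theorem covers every sum $f_1+\dots+f_N$ of real periodic distributions of class $H^{-1/2}$, whatever their periods. The proof estimates solutions of the Lax pair in Banach algebra norms.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the initial value problem for the Korteweg--de Vries equation
\begin{equation}\label{KDV}
u_t+u_{xxx}=6uu_x,\qquad u(0)=f,
\end{equation}
where $f$ is a quasi periodic or almost periodic distribution on $\R$. A Galilean transformation removes the mean value, so all data will have mean zero.

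For periodic data, Bourgain \cite{Bo} proved global well-posedness in $L^2(\T)$. Kenig, Ponce and Vega \cite{KPV} reached $H^{-1/2}(\T)$ locally in time, and Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} did so globally. Below this regularity the flow is not uniformly continuous \cite{CCT}, although it is continuous down to $H^{-1}(\T)$ by Kappeler and Topalov \cite{KT}; see also Killip and Vi\c san \cite{KV}.

Tsugawa \cite{Ts} extended the local theorem of \cite{KPV} to quasi periodic data. Let $\al\in\R^N$ have rationally independent entries. We identify $f=\sum\hat f(k)e^{i\al\cdot kx}$ with a Fourier series on $\T^N$.

\begin{defn}
For $\si\in\R^N$ and $a\in\R$, put $\om(k)=\prod_j\LR{k_j}^{\si_j}$. The space $G^{\si,a}$ of \cite{Ts} has the norm
\[
\|f\|_{G^{\si,a}}=\big\||\al\cdot k|^a\om(k)\hat f(k)\big\|_{\ell^2(\Z^N\setminus\{0\})}.
\]
We put $G^\infty=\bigcap_\si G^{\si,-1/2}$. A \emph{smooth solution} on an interval $I$ is a solution of \eqref{KDV} in $C^\infty(I;G^\infty)$, for some $\al$.
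\end{defn}

The main theorem of \cite{Ts} is local well-posedness in $G^{\si,-1/2}$, for complex data, when
\[
\text{(A)}\qquad \si_j=c(1-\theta_j)\quad\text{with}\quad c>1/2,\quad \theta_j\ge0,\quad \textstyle\sum_j\theta_j=1 .
\]
It applies to sums of $N$ periodic functions of class $H^s$, $s>-1/(2N)$. Global existence was left open there, since the conserved quantities are averages over $\T^N$ and do not control the norm.

The later global results that we know require much more regularity. Damanik and Goldstein \cite{DG} treated small analytic data with Diophantine $\al$; see also \cite{BDGL}. Kotani \cite{Ko} constructed solutions for smooth almost periodic data. Recently Wang \cite{Wa} proved global well-posedness in $C_b^\infty(\R)$, and in $H^s(\T^N)$ for integers $s>N/2+80$. Locally in time, Schippa revisited Tsugawa's theorem through Strichartz estimates \cite{Sc1} and proved well-posedness in $H^s(\T^N)$ for $s>(N+1)/2$ \cite{Sc2}. Chapouto, Killip and Vi\c san \cite{CKV} showed that bounded solutions are unique, and that they can lose Bohr almost periodicity.

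We solve the global problem in Tsugawa's spaces. Our assumption is
\[
\text{(B)}\qquad \si_j\ge0\ \text{ for all } j,\qquad \sum_{j\in S}\si_j>\frac{\#S-1}2\ \text{ whenever }\#S\ge2 .
\]
These inequalities appear in \cite[Remark 1.3]{Ts}. They follow from (A), and are weaker for $N\ge3$, as $\si=(0,1,3)$ shows. As in \cite{KT,KV}, the flow on rough data means the unique continuous extension of the map that sends a trigonometric polynomial to its smooth solution.

\begin{thm}\label{main}
{\upshape(i)} Assume {\upshape(B)}. For every $T>0$, the flow of \eqref{KDV} extends to a real analytic map from the real elements of $G^{\si,-1/2}$ to $C([-T,T];G^{\si,-1/2})$.

{\upshape(ii)} Let $N\ge2$, $a\in\R$, and suppose that {\upshape(B)} fails. Then the flow on real data is not Lipschitz near $0$ in $G^{\si,a}$, on any time interval. If moreover $\sum_j\si_j>0$, there are real smooth solutions $u_n$ and times $t_n\to0$ with $\|u_n(0)\|_{G^{\si,a}}\to0$ and $\|u_n(t_n)\|_{G^{\si,a}}\to\infty$.
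\end{thm}

\begin{rem}
Under (A) the extension agrees with the local flow of \cite{Ts}, by density. Hence all real solutions constructed there are global. For $N=1$, part (i) is the theorem of \cite{CKSTT}. By (ii), the results below $H^{-1/2}$ in \cite{KT,KV} do not survive in these spaces when a second frequency is added, however large $\si_2$ is.
\end{rem}

Part (i) follows from a theorem in which the frequencies are arbitrary. Fix even functions $\eta\in C_c^\infty(-1,1)$ and $\eta_0\in C_c^\infty(-2,2)$ with values in $[0,1]$, such that $\sum_n\eta(\cdot-n)=1$ and $\eta_0=1$ on $[-1,1]$. Let $P_n^\e$ and $S_\nu$ have the symbols $\eta(\xi/\e-n)$ and $\eta_0(\xi/\nu)$, and put $\Delta_\nu=S_\nu-S_{\nu/2}$.

\begin{defn}
Let $\Gamma$ be a subgroup of $\R$. A Banach algebra $\A$ of functions on $\R$, with $\|1\|_\A=1$, is \emph{admissible} if
\begin{itemize}
\item the trigonometric polynomials with frequencies in $\Gamma$ form a dense subspace;
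\item translations and complex conjugation are isometries;
\item for each $\xi\in\Gamma$, $\|e^{in\xi x}\|_\A$ grows at most polynomially in $n$.
\end{itemize}
We define $X(\A)$ as the completion of these polynomials with mean zero in the norm
\[
\|f\|_{X(\A)}^2=\sum_{\nu\in2^\Z}c_\nu(f)^2,\qquad
c_\nu(f)^2=\nu^{-1}\sum_{n\in\Z}\big\|P_n^{\nu^{-1/2}}\Delta_\nu f\big\|_\A^2 .
\]
We write $X_\infty$ when $\Gamma=\R$ and $\|\cdot\|_\A$ is the supremum norm.
\end{defn}

Point evaluations are characters, so $\|F\|_{L^\infty}\le\|F\|_\A$ and $X(\A)\subset X_\infty\subset\mathcal S'(\R)$. For $\nu\le1$ we have $c_\nu(f)\sim\nu^{-1/2}\|\Delta_\nu f\|_\A$.

\begin{thm}\label{general}
Let $\A$ be admissible.

{\upshape(i)} For each $r>0$ there is $T>0$, independent of $\A$, such that the flow extends to a holomorphic map from $\{f\in X(\A):\|f\|_{X_\infty}<r\}$ to $C([-T,T];X(\A))$.

{\upshape(ii)} For every $T>0$, the flow extends to a real analytic map from the real elements of $X(\A)$ to $C([-T,T];X(\A))$.
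\end{thm}

Let $\W$ be the algebra of absolutely convergent sums $\sum c_je^{i\xi_jx}$, $\xi_j\in\R$.

\begin{cor}\label{cor}
Equation \eqref{KDV} is globally well-posed for real data in $X(\W)$. This space contains every finite sum of mean zero periodic distributions of class $H^{-1/2}$, with arbitrary periods. It also contains every series $\sum c_je^{i\xi_jx}$ with $\sum|\xi_j|^{-1/2}|c_j|<\infty$.
\end{cor}

Thus the condition $s>-1/(2N)$ of \cite{Ts} becomes $s\ge-1/2$, for all $N$ and all times.

\begin{rem}
We keep Tsugawa's weight at low frequencies, so the unweighted results of \cite{Wa,Sc2} are not contained in ours. Proposition \ref{ill} shows that $a=-1/2$ is the only possible exponent when $N\ge2$ and $\min_j\si_j=0$. We do not determine all possible $a$ when $\min_j\si_j>0$.
\end{rem}

The proof rests on two a priori estimates, which we state for positive times. The constants in the first do not depend on the algebra.

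\begin{prop}\label{complex}
There are absolute constants $\de_0,C_0>0$ with the following property. Let $\A$ be admissible and let $u$ be a complex smooth solution on $[0,T]$, with $T\le1$ and $\al\in\Gamma^N$. If $\sup_t\|u(t)\|_{X(\A)}\le\de_0$, then $\sup_t\|u(t)\|_{X(\A)}\le C_0\|u(0)\|_{X(\A)}$.
\end{prop}

\begin{prop}\label{real}
For each $T>0$ there is $\de_T>0$ with the following property. Let $u$ be a real smooth solution on $[0,T']\subset[0,T]$ with $\|u(0)\|_{X_\infty}\le r$. Suppose that $K\ge1$ is dyadic and
\begin{equation}\label{tail}
\sum_\nu\min\{1,\nu/K\}^{1/2}c_\nu(u(0))^2\le\de_T^2,
\end{equation}
where $c_\nu$ refers to $X_\infty$. Then $\sup_t\|u(t)\|_{X_\infty}\le C(T,K,r)$.
\end{prop}

To each frequency interval of length $\e$ we attach a solution of the Lax pair whose spectral parameter has real part about $\e$. Its square gives an almost linear equation for that interval, which leads to Proposition \ref{complex}. Its logarithmic derivative gives a positive conserved density, which we follow at the group velocity to prove Proposition \ref{real}. A change of norm on $\A$, in the spirit of Wiener's lemma, links the two estimates.

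Several ideas come from earlier work. The Miura map \cite{Mi} was used at this regularity in \cite{CKSTT}, and microscopic conservation laws are central in \cite{KV}. Families of spectral parameters control modulation norms in \cite{OW,HKVZ}. The closest precedent for Proposition \ref{real} is Klaus's work \cite{Kl} on the defocusing cubic Schr\"odinger equation in $M^{\infty,1}$. He combines Weyl solutions at several heights and integrates the resulting densities over moving windows.

We write $A\lec B$ for $A\le CB$, and $A\sim B$ if also $B\lec A$. A prime on a function, or $\p$, denotes $\p_x$. We put $\|F\|_{L^p_\ell}=\sup_{x_0}\|F\|_{L^p(x_0,x_0+\ell)}$. Section 2 collects lemmas, and Section 3 proves the two propositions. The well-posedness statements are proved in Section 4, and Theorem \ref{main}(ii) in Section 5.

\section{preliminary lemmas}

\begin{lem}\label{smooth}
Each $f\in G^\infty$ has a unique maximal smooth solution, which is real if $f$ is. It continues as long as its $G^{(1,\dots,1),-1/2}$ norm stays bounded. On compact subintervals it depends holomorphically on $f$ in each $G^{(m,\dots,m),-1/2}$, $m\ge1$.
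\end{lem}

\begin{proof}
The exponents $(m,\dots,m)$ satisfy (A) for $N\ge2$, and the case $N=1$ is contained in $N=2$. By \cite[Proposition 4.1]{Ts}, a solution exists for a time depending only on the norm of $f$, and is unique in a Bourgain space which locally contains all smooth solutions. It is the fixed point of a quadratic contraction, hence holomorphic in $f$. The flow commutes with translations of $\T^N$. It therefore preserves the smooth vectors of this group action, which form $G^\infty$. Smoothness in $t$ follows from the equation.
\end{proof}

\begin{lem}\label{alg}
Under {\upshape(B)} there is an admissible algebra $\A_\si$ with $X(\A_\si)=G^{\si,-1/2}$.
\end{lem}

\begin{proof}
We claim that, uniformly in $k$ and in intervals $I$ of length $4$,
\begin{equation}\label{slab}
\sum_{l:\ \al\cdot l\in I}\frac{\om(k)^2}{\om(l)^2\om(k-l)^2}\lec1 .
\end{equation}
This is clear if $\si_i\ge0$ and $\si_j>1/2$ for all $j\ne i$, because the coordinates $l_j$, $j\neq i$, determine $l_i$ up to $O(1)$ choices. In general, (B) gives $\sum_j(1-\si_j/c)_+\le1$ for some $c>1/2$. Choose $\theta_j\ge(1-\si_j/c)_+$ with sum $1$, and put $\tau_j=\si_j-c(1-\theta_j)\ge0$. Then $\si=\sum_i\theta_i\{\tau+c(1,\dots,1)-ce_i\}$, and H\"older's inequality reduces \eqref{slab} to the first case.

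Put $\|F\|_\om=\|\om\hat F\|_{\ell^2(\Z^N)}$. Let $\A_\si$ be the closure of the trigonometric polynomials in the algebra of pointwise multipliers for this norm. Since $\|F^n\|_{L^2(\T^N)}\le\|F\|_{\A_\si}^n$, its norm dominates the supremum norm, and it is admissible. If the frequencies of $F$ lie in an interval of length $4$, then \eqref{slab} and the Schwarz inequality give $\|F\|_{\A_\si}\sim\|F\|_\om$. This applies to each term in the norm of $X(\A_\si)$.
\end{proof}

\begin{lem}\label{renorm}
If $f\in X(\A)$ and $\|f\|_{X_\infty}<r$, then $\A$ has an equivalent admissible norm $\|\cdot\|_{\A'}$ with $\|f\|_{X(\A')}<3r$.
\end{lem}

\begin{proof}
Take a trigonometric polynomial $f_0$ close to $f$ in $X(\A)$. Its frequencies lie in a group $\al\cdot\Z^N\subset\Gamma$. For polynomials with frequencies in this group, let $\deg$ be the largest $\sum_j|k_j|$ that occurs. Fix $R>\deg f_0$ and put
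\[
\|F\|_{\A'}=\inf\sum_j\|H_j\|_\A\,\|F_j\|_{L^\infty}\,e^{(\deg F_j)/R}.
\]
The infimum is over finite decompositions $F=\sum H_jF_j$, with $H_j\in\A$ and such polynomials $F_j$. This is a submultiplicative norm, invariant under translations and conjugation, and $\|F\|_{L^\infty}\le\|F\|_{\A'}\le\|F\|_\A$. Polynomial growth gives $\|F_j\|_\A\le C_Re^{(\deg F_j)/R}\|F_j\|_{L^\infty}$, so the two norms are equivalent. Finally $\|f\|_{X(\A')}\le e\|f_0\|_{X_\infty}+\|f-f_0\|_{X(\A)}<3r$.
\end{proof}

For the rest of this section, fix $\e>0$ and write $P_n=P_n^\e$. We let $\|\cdot\|$ be either
\begin{itemize}
\item[(I)] the norm of an admissible algebra, or
\item[(II)] the norm $\e^{1/2}\|\cdot\|_{L^2_\ell}$, where $\e\ell\ge1$.
\end{itemize}
Put $[F]_p=\big\|\,\|P_nF\|\,\big\|_{\ell^p_n}$. All implicit constants are independent of these choices.

\begin{lem}\label{calc}
For $1+1/r=1/p+1/q$ and $\e_1>0$ we have
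\begin{gather}
\|P_nm(-i\p)F\|\lec\sup_{|\xi-n\e|\le2\e}\big(|m(\xi)|+\e|m'(\xi)|\big)\,\|P_nF\|,\label{mult}\\
\|F\|_{L^\infty}\lec[F]_1,\qquad [FH]_r\lec[F]_p[H]_q,\label{young}\\
\sum_n\|P_n^{\e_1}F\|^2\lec\max\{\e_1/\e,\e/\e_1\}\,[F]_2^2.\label{res}
\end{gather}
In case {\upshape(II)} the maximum in \eqref{res} can be replaced by $1$ if $\e_1\ge\e$, and
\begin{equation}\label{HY}
\e^{1/p'}\|F\|_{L^{p'}_\ell}\lec[F]_p,\qquad 1\le p\le2,\quad 1/p+1/p'=1 .
\end{equation}
\end{lem}

\begin{proof}
Convolution with an integrable kernel is bounded for $\|\cdot\|$, so \eqref{mult} follows from $H^1\subset\mathcal FL^1$. We have $\|P_nF\|_{L^\infty}\lec\|P_nF\|$, by Bernstein's inequality in case (II). Hence $\|P_mF\,P_nH\|\lec\|P_mF\|\|P_nH\|$ in both cases, and Young's inequality gives \eqref{young}. For \eqref{res}, count the intervals of one partition that meet an interval of the other and use the Schwarz inequality.

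In case (II), multiply $F$ by a Schwartz function adapted to $(x_0,x_0+\ell)$ with Fourier support in $[-1/\ell,1/\ell]$. The pieces $P_nF$ become almost orthogonal in $L^2(\R)$. This gives \eqref{HY} for $p=2$ and, applied to $P_n^{\e_1}F$, the improvement of \eqref{res}. Interpolation with $p=1$ gives the other $p$.
\end{proof}

Now let $\ka\ge1$ be dyadic with $\e\le2\ka$, and let $u$ be a smooth solution. We assume that $v=(\p+2\ka)^{-1}u$ satisfies
\begin{equation}\label{hyp}
[v(t)]_2+(\e/\ka)^{1/6}[v(t)]_{3/2}\le\e\ga(t),
\end{equation}
where $\ga$ is below a small absolute constant. Let $\cN$ be the set of $n\in\Z$ for which there is $\la\in\R$ with
\begin{equation}\label{lam}
\ka/4\le|\la|\le\ka,\qquad|2\la+n\e|\le5\e .
\end{equation}
It has $O(\ka/\e)$ elements. It contains all $n$ with $P_n\Delta_\ka\ne0$ and, if $\e\ge\ka$, all $n$ with $P_nS_\ka\ne0$.

\begin{lem}\label{miura}
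There is a smooth $w$, real if $u$ is, such that
\begin{gather}
u=w'+2\ka w+w^2,\qquad w_t=J',\quad J=-w''+6\ka w^2+2w^3,\label{gardner}\\
[w]_2+(\e/\ka)^{1/6}[w]_{3/2}\lec\e\ga,\label{wb}\\
(\ka\e)^{-2}\sum_{n\in\cN}\|P_nu\|^2\lec\e^{-2}\sum_{n\in\cN}\|P_nw\|^2+\ga^4.\label{uw}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{mult}, the function $H=(\p+2\ka)^{-1}F$ satisfies $[H]_2+(\e/\ka)^{1/6}[H]_{3/2}\lec\e^{-1}[F]_\infty$. Since $[w^2]_\infty\lec[w]_2^2$, the equation $w=v-(\p+2\ka)^{-1}w^2$ is solved by contraction, and \eqref{wb} and \eqref{uw} follow. The fixed point is analytic in $v$ and commutes with translations, so all its derivatives in $t$ and $x$ have finite norms. By Miura's identity, $d=w_t-J'$ satisfies
\[
(\p+2\ka+2w)d=u_t+u'''-6uu'=0.
\]
Thus $[d]_2\lec\ga[d]_2$, and $d=0$.
\end{proof}

Put $U=2\ka w+w^2$, $u_\pm=U\pm w'$ and
\[
b_n=\e^{-1}\big\|\LR{m-n}^{-1}\|P_mw\|\big\|_{\ell^{4/3}_m}.
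\]
Young's inequality in $\ell^{3/2}$, applied to $b_n^{4/3}$, gives
\begin{equation}\label{bn}
\textstyle\sum_nb_n^2\lec\ga^2 .
\end{equation}
For $n\in\cN$, take $\la$ as in \eqref{lam} and $\mu\in\{\e,2\e\}$. We put
\[
\z=\mu+i\la,\qquad\be=\ka/\z,\qquad R_\z=(\p+2\z)^{-1}.
\]
Then $|\be|\sim|1\pm\be|\sim1$.

\begin{lem}\label{ricc}
There is a smooth $g$ such that, with $h=\be+g$,
\begin{gather}
g'+2\z g=w(1-h^2),\label{geq}\\
[g]_1\lec\ga,\qquad[g]_{4/3}\lec b_n,\qquad[g-(1-\be^2)R_\z w]_{4/3}\lec\ga b_n.\label{gb}
\end{gather}
There is also a nowhere vanishing $\psi$ such that $\psi_\pm=\psi(1\pm h)$ satisfy
\begin{equation}\label{lax}
\psi_\pm'=\pm(\ka+w)\psi_\pm+(\z\pm\ka)\psi_\mp,\qquad
\p_t\psi_\pm=(2u_\pm-4\z^2)\psi_\pm'-u_\pm'\psi_\pm .
\end{equation}
Consequently $\psi_\pm''=(u_\pm+\z^2)\psi_\pm$, and
\begin{equation}\label{psi}
\psi'/\psi=\z+wh,\qquad\psi_t/\psi=(2U-4\z^2)(\z+wh)-2\z w'g-w''h .
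\end{equation}
\end{lem}

\begin{proof}
By \eqref{mult}, $\|P_mR_\z F\|\lec\e^{-1}\LR{m-n}^{-1}\|P_mF\|$. Hence $[R_\z w]_1\lec\ga$ and $[R_\z w]_{4/3}\lec b_n$. H\"older's inequality and \eqref{young} also give
\[
[R_\z(wF)]_p\lec\ga[F]_p,\qquad1\le p\le2 .
\]
So $g=R_\z\{w(1-\be^2-2\be g-g^2)\}$ is solved by contraction in $[\cdot]_1$, and \eqref{gb} follows. Smoothness follows as for $w$.

The system \eqref{lax} is the Lax pair of the Gardner equation in \eqref{gardner}, so it is compatible. It induces two compatible Riccati equations for $(\psi_+-\psi_-)/(\psi_++\psi_-)$, and the one in $x$ is \eqref{geq}. The defect $d$ of $h$ in the one in $t$ therefore solves $d'=-2(\z+wh)d$. This gives $[d]_2\lec\ga[d]_2$, so $d=0$. Hence a solution of \eqref{lax} with ratio $h$ at one point has ratio $h$ everywhere. Adding the equations for $\psi_+$ and $\psi_-$ gives \eqref{psi}.
\end{proof}

\begin{lem}\label{low}
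Let $\nu\le1$ and $\ka^{-2}\in\{\nu,\nu/2\}$. Suppose that, for some admissible $\A$, $\ka\|\Delta_\nu w^2\|_\A+\|\Delta_\nu w^3\|_\A\lec\ga^2$ on $[0,T]$. Then
\[
c_\nu(u(t))\le C_T\Big(c_\nu(u(0))+\ga(0)^2+\ga(t)^2+\int_0^t\ga^2\Big).
\]
\end{lem}

\begin{proof}
The function $F=\Delta_\nu(\p+2\ka)w$ differs from $\Delta_\nu u$ by $O(\nu^{1/2}\ga^2)$ in $\A$. By \eqref{gardner}, $F_t+F'''=\Delta_\nu(\p+2\ka)\p(6\ka w^2+2w^3)$, which is also $O(\nu^{1/2}\ga^2)$. Since $\|F'''\|_\A\lec\|F\|_\A$, Gronwall's inequality applies.
\end{proof}

\section{proof of the a priori estimates}

If $F$ has frequencies $O(\nu)$, H\"older's inequality gives
\begin{equation}\label{holder}
(\e/\ka)^{1/6}[F]_{3/2}\lec(1+\nu/\ka)^{1/6}[F]_2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{complex}]
Put $\de=\sup_t\|u\|_{X(\A)}$ and $c_\nu=c_\nu(u(t))$. Fix a dyadic $\ka\ge1$, take $\e=\ka^{-1/2}$, and use the norm (I). By \eqref{mult} and \eqref{res},
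\[
[\Delta_\nu v]_2\lec\e\min\{\nu/\ka,\ka/\nu\}^{1/4}c_\nu.
\]
In view of \eqref{holder}, \eqref{hyp} holds with
\begin{equation}\label{env}
\ga=\ga_\ka=C\sum_\nu\min\{\nu/\ka,\ka/\nu\}^{1/12}c_\nu,\qquad\sum_\ka\ga_\ka^2\lec\sum_\nu c_\nu^2 .
\end{equation}
By \eqref{young} and \eqref{wb},
\begin{equation}\label{w23}
\ka[w^2]_\infty+[w^3]_\infty\lec\ga^2 ,
\end{equation}
so Lemma \ref{low} controls $c_\nu$ for $\nu\le1$. We shall prove
\begin{equation}\label{goal1}
c_\ka(t)\lec\ga(0)+\de\ga(t)+\int_0^t\ga .
\end{equation}
The proposition then follows by taking $\ell^2$ norms, absorbing the terms with a factor $\de$, and using Gronwall's inequality.

Fix $n\in\cN$, take $\z=\e+i\la$, and put $\cT=\p_t+12\z^2\p$. We write $\cO(F)$ for the product of $F$ and a polynomial in $g$ of bounded degree with bounded constant coefficients.

\emph{Step 1: the phase.} From \eqref{geq} we have
\[
w''h+2\z w'g=\p\big\{(wh)'+6\z wg-\tfrac32w^2(1-h^2)\big\}-(4\z w+w^2h)g'.
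\]
Inserting this in \eqref{psi} and using \eqref{geq} again, we find
\begin{gather*}
\cT\log\psi=8\z^3+\be(J+12\z^2w)+H,\\
H=\cO(\ka w^2)+\cO(w^3)-\p\big\{(wg)'+6\z wg+\cO(w^2)\big\}.
\end{gather*}
Since $\p\log\psi=\z+\be w+wg$ and $\cT w=(J+12\z^2w)'$, it follows that $\cT(wg)=H'$. Define
\[
\phi=\p^{-1}\big\{\be(1-S_{\ka^{-2}})w+(1-S_\e)(wg)\big\},\qquad\Phi=\log\psi-\phi .
\]
Then
\begin{align*}
\Phi'&=\z+\be S_{\ka^{-2}}w+S_\e(wg),\\
\cT\Phi&=8\z^3+\be S_{\ka^{-2}}(J+12\z^2w)+S_\e H .
\end{align*}
For $\nu\lec\e$, the formula $w=(\p+2\ka)^{-1}(u-w^2)$ gives $\|S_\nu w\|\lec\de(\ka^{-1}\nu^{1/2}+\ka^{-2})$. This is where the low frequency weight enters. Summing over dyadic $\nu$ between $\ka^{-2}$ and $\e$, we get $[\p^{-1}(S_\e-S_{\ka^{-2}})w]_1\lec\de$. We also have $[\p^{-1}(1-S_\e)F]_1\lec\e^{-1}[F]_2$ and $[wg]_2\lec\e\de$. Together with \eqref{w23} and $\ka\e^2=1$, these bounds yield
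\begin{equation}\label{phase}
[\phi]_1\lec\de,\qquad[\Phi'-\z]_1\lec\e\de,\qquad[\cT\Phi-8\z^3]_1\lec\de .
\end{equation}

\emph{Step 2: squared solutions.} By Lemma \ref{ricc}, $\cT\psi_\pm^2=\p\{2(\psi_\pm^2)''-6u_\pm\psi_\pm^2\}$. We use the combination
\[
Z=\tfrac14\big\{(1-\be)^2\psi_+^2-(1+\be)^2\psi_-^2\big\}=\psi^2g(1-\be h).
\]
By \eqref{lax},
\begin{align*}
u_\pm\psi_\pm^2&=\pm(w\psi_\pm^2)'\mp2w\psi_\pm\psi_\pm'+U\psi_\pm^2\\
&=(\psi^2\cO(w))'+\psi^2\cO(\ka w)+\psi^2\cO(w^2).
\end{align*}
By \eqref{geq} and \eqref{psi}, $(\psi^2g)'=\psi^2w(1-\be^2+g^2)$. Hence $\psi^2\cO(w)=(\psi^2\cO(g))'+\psi^2\cO(wg)$, and we obtain
\begin{equation}\label{Zeq}
\begin{split}
\cT Z={}&\p^3\big(\psi^2\cO(g)\big)+\p^2\big(\psi^2\{\cO(\ka g)+\cO(wg)\}\big)\\
&+\p\big(\psi^2\{\cO(\ka wg)+\cO(w^2)\}\big).
\end{split}
\end{equation}

\emph{Step 3: localization.} Put $Y=e^{-2\Phi}Z=e^{2\phi}g(1-\be h)$ and $z=P_nY$. By \eqref{gb} and \eqref{phase}, $[Y-(1-\be^2)^2R_\z w]_{4/3}\lec\de b_n$. Therefore
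\begin{equation}\label{zw}
[Y]_\infty\lec b_n,\qquad\e^{-1}\|P_nw\|\lec\|z\|+\de b_n .
\end{equation}
We have $e^{-2\Phi}\p e^{2\Phi}=(\p+2\z)+2(\Phi'-\z)$, and $\Phi'-\z$ has frequencies $O(\e)$. So \eqref{mult}, \eqref{lam} and \eqref{phase} give
\[
\|P_ne^{-2\Phi}\p^j(\psi^2F)\|\lec\e^j[e^{2\phi}F]_\infty\lec\e^j[F]_\infty,\qquad j\le3 .
\]
Multiply \eqref{Zeq} by $e^{-2\Phi}$ and apply $P_n$. Since $[wg]_\infty\lec\e b_n$ and $\ka\e^2=1$, we get
\[
\|z_t+12\z^2z'+16\z^3z\|\lec b_n+\e^3\ga^2 .
\]
The symbol of $12\z^2\p+16\z^3$ has real part $-24\e\la(\xi+2\la)+16\e^3$, which acts boundedly on $z$ by \eqref{mult}. Its imaginary part is affine in $\xi$, so it generates translations and constant phase rotations. These are isometries of $\A$. Thus
\[
\|z(t)\|\lec b_n(0)+\int_0^t(b_n+\e^3\ga^2).
\]
Take the $\ell^2$ norm over the $O(\e^{-3})$ elements of $\cN$. Then \eqref{zw}, \eqref{bn} and \eqref{uw} give \eqref{goal1}.
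\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
\emph{Step 1: a norm in which the data are small.} For dyadic $\ka\ge K$ put
\[
\e_\ka=K^{7/4}\ka^{-3/4}+\ka^{-1/2},\qquad\ell_\ka=\ka\e_\ka .
\]
Then $\e_\ka\le2\ka$ and $\e_\ka\ell_\ka\ge1$. Let $u_K=S_Ku$ and $u_\ka=\Delta_\ka u$ for $\ka>K$. Define
\[
e_\ka^2=\frac1{\ka\ell_\ka}\sum_n\|P_n^{\e_\ka}u_\ka\|_{L^2_{\ell_\ka}}^2,\qquad E^2=\sum_{\ka\ge K}e_\ka^2 .
\]
The almost orthogonality in Lemma \ref{calc} gives $e_\ka\lec c_\ka$ for $\ka>K$, and $e_K\lec\sum_{\nu\le K}(\nu/K)^{1/2}c_\nu$. Hence $E$ is continuous in $t$, and $E(0)\lec\de_T$ by \eqref{tail}.

Fix $\ka\ge K$ and use the norm (II) with $\e=\e_\ka$, $\ell=\ell_\ka$. For $\nu\le\ka$ we apply \eqref{res} and cover an interval of length $\ell$ by intervals of length $\ell_\nu$. For $\nu\ge\ka$ we apply the improved form of \eqref{res}. The result is
\[
[(\p+2\ka)^{-1}u_\nu]_2\lec
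\begin{cases}
\e(\ell_\nu/\ell)^{1/2}e_\nu\le\e(\nu/\ka)^{1/8}e_\nu,&\nu\le\ka,\\
(\e\e_\nu)^{1/2}e_\nu\le\e(\ka/\nu)^{1/4}e_\nu,&\nu\ge\ka .
\end{cases}
\]
So, while $E$ is small, \eqref{hyp} holds with $\ga=\ga_\ka$ defined by \eqref{env} with $e_\nu$ in place of $c_\nu$. We shall prove, with absolute constants,
\begin{equation}\label{goal2}
e_\ka(t)^2\lec\ga(0)^2+\ga(t)^3+\int_0^t\ga^2 .
\end{equation}

\emph{Step 2: a conservation law.} Fix $n\in\cN$ and $\z=\mu+i\la$. The function
\[
m=\psi_+'/\psi_+=\z+w-2\z g/(1+h)
\]
satisfies $m'+m^2=u+\z^2$ and $m_t+m'''=(2m^3-6\z^2m)'$. Define real functions $y$ and $q$ by
\[
m=w+q+\mu/y+i\la y ,
\]
and put $s=w+q$. Then $|y-1|+|q|/\ka\lec|g|\lec\ga$, and the Riccati equation becomes
\begin{equation}\label{yq}
\begin{split}
y'&=-2ys,\\
q'&=\la^2(y^2-1)-q^2+2\ka w+O(\e\ka|g|+\ka|wg|+\e|w|).
\end{split}
\end{equation}
The imaginary part of the evolution equation is the first identity below. The second follows from it by the chain rule and $y'=-2ys$:
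\begin{align*}
(\p_t+\p^3)y&=\p\big\{6s^2y-2\la^2y^3+6(\la^2-\mu^2)y-6\mu^2/y\big\},\\
(\p_t+\p^3)y^{-1}&=\p\big\{6s^2/y+6\la^2y+6(\la^2-\mu^2)/y+2\mu^2/y^3\big\}.
\end{align*}
Thus $\rho=y+1/y-2$ satisfies $\rho_t-12\la^2\rho'+\rho'''=j'$, where
\[
j=6s^2(y+1/y)-2\la^2(y^3+3/y-4)+2\mu^2(y^{-3}-6/y-3y+8).
\]
The last term is $O(\e^2|g|^2)$.

\emph{Step 3: the flux.} The largest part of $j$ is a derivative. Indeed, put
\[
Q(q,y)=\frac{6q}y-2qy-8\la\arctan\frac q{\la(1+y)} .
\]
Its Taylor expansion at $(0,1)$ begins with $-6q(y-1)$, and
\[
\{\la^2(y^2-1)-q^2\}Q_q-2yqQ_y=6q^2(y+1/y)-2\la^2(y^3+3/y-4).
\]
By \eqref{yq}, we conclude that
\[
j=\p Q+12w\{q+\ka(y-1)\}+O(w^2+\ka|w||g|^2+\e\ka|g|^2).
\]
Moreover $q+\ka(y-1)=\ka\operatorname{Re}(cg)+O(\e|g|+\ka|g|^2)$. Here the constant
\[
c=\frac{2\la^2(1-i\ka/\la)}{\ka(\ka+i\la)}
\]
is bounded and does not depend on $\mu$.

The term $\ka w\operatorname{Re}(cg)$ is too large, so we subtract two conservation laws. Let the indices $1$ and $2$ refer to $\mu=\e$ and $\mu=2\e$, with the same $\la$. Put $g_3=(2\z_1-\p)^{-1}w$ and $B=|g_1|+|g_2|+|g_3|$. Since $w$ is real, $[g_3]_{4/3}\lec b_n$. We have
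\[
w(g_1-g_2)=-\{g_3(g_1-g_2)\}'+g_3(\p+2\z_1)(g_1-g_2),
\]
and \eqref{geq} gives
\[
(\p+2\z_1)(g_1-g_2)=2\e g_2+w(h_2^2-h_1^2)=O(\e B+|w|B+\e|w|/\ka).
\]
Therefore
\[
j_1-j_2=\p\,O(\ka B^2)+O(w^2+\ka|w|B^2+\e\ka B^2).
\]
Let $\chi=\operatorname{sech}((x-x_0+12\la^2t)/\ell)$ and $M=\e\int\chi(\rho_1-\rho_2)\,dx$. We integrate by parts, and use $\ell^{-1}\le\e\le2\ka$ and \eqref{HY} with $p=2,\,4/3$. This gives
\begin{equation}\label{dM}
|M_t|\lec\frac\e\ell\int\chi\,(w^2+\ka|w|B^2+\e\ka B^2)\,dx\lec\frac\e\ka\ga^2+b_n^2 .
\end{equation}

\emph{Step 4: coercivity.} Clearly $|M|\lec b_n^2$. Put $\tilde u=(\p+2\ka)w$, so that $R_\z\tilde u=w-2(\z-\ka)R_\z w$. By \eqref{gb}, $\|m-\z-R_\z\tilde u\|\lec\ka\ga b_n$. Taking imaginary parts, we get $\|y-1+2R_\z R_{\bar\z}\tilde u\|\lec\ga b_n$. Since $\rho=(y-1)^2/y$,
\[
M=4\e\int\chi\big(|R_{\z_1}R_{\bar\z_1}\tilde u|^2-|R_{\z_2}R_{\bar\z_2}\tilde u|^2\big)\,dx+O(\ga b_n^2).
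\]
For bounded $F$ and $H=R_{\z_1}R_{\z_2}F$ we have
\[
|R_{\z_1}F|^2-|R_{\z_2}F|^2=12\e^2|H|^2+2\e(|H|^2)'.
\]
Since $|\chi'|\le\e\chi$, its integral against $\chi$ is at least $10\e^2\int\chi|H|^2$. Apply this to $F=R_{\bar\z_1}\tilde u$, and apply the version with $\bar\z_1,\bar\z_2$ to $F=R_{\z_2}\tilde u$. Adding the results and using \eqref{mult}, we obtain
\[
\e^{-2}\|P_nw\|^2\lec\|\e R_{\z_1}R_{\z_2}R_{\bar\z_1}\tilde u\|^2\lec\sup_{x_0}|M|+\ga b_n^2 .
\]
Now integrate \eqref{dM} and sum over $\cN$. By \eqref{bn} and \eqref{uw}, this proves \eqref{goal2}.

\emph{Step 5: conclusion.} Summing \eqref{goal2} over $\ka$ gives $E(t)\le Ce^{Ct}E(0)$ as long as $E$ is small. If $\de_T$ is small enough, this holds on $[0,T']$ by continuity. Since $\e_\ka\le2K^2\ka^{-1/2}$, Bernstein's inequality and \eqref{res} give $\sum_{\nu>K^{-2}}c_\nu^2\le C_KE^2$.

For $\nu\le K^{-2}$ take $\ka\ge K$ as in Lemma \ref{low}. Then $\nu\ell\lec1$, so $\|\Delta_\nu F\|_{L^\infty}\lec\ell^{-1}\|F\|_{L^1_\ell}$. By \eqref{HY} and \eqref{wb}, the hypothesis of Lemma \ref{low} holds for the supremum norm. That lemma bounds the remaining part of $\|u(t)\|_{X_\infty}$.
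\end{proof}

\section{well-posedness results}

Negative times are handled by the symmetry $(t,x)\mapsto(-t,-x)$, which preserves the class of admissible algebras.

\begin{prop}\label{local}
For each $r>0$ there are $T(r),C(r)>0$ such that the following holds for all admissible $\A$. If $f\in G^\infty$, $\al\in\Gamma^N$ and $\|f\|_{X(\A)}<r$, the smooth solution exists on $[-T,T]$. The flow extends to a holomorphic map from the open ball of radius $r$ in $X(\A)$ to $C([-T,T];X(\A))$, bounded by $C(r)$.
\end{prop}

\begin{proof}
For dyadic $L\ge1$ put $f_L=L^{-2}f(\cdot/L)$, and let $\A_L$ be the correspondingly dilated algebra. Then
\[
\|f_L\|_{X(\A_L)}^2=L^{-3}\sum_\nu\nu^{-1}\sum_n\big\|P_n^{L^{3/2}\nu^{-1/2}}\Delta_\nu f\big\|_\A^2 .
\]
By \eqref{res}, the ratio $\|f_L\|_{X(\A_L)}/\|f\|_{X(\A)}$ lies between $C^{-1}L^{-9/4}$ and $CL^{-3/4}$. Polynomial growth shows that $G^\infty$ embeds continuously in $X(\A)$. Hence scaling, Proposition \ref{complex} and a continuity argument give $T(r)$ and $C(r)$ with the following property, for every $\A$. A smooth solution with $\|f\|_{X(\A)}<6r$ is bounded by $C(r)$ in $X(\A)$ for $|t|\le T$, as long as it exists.

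Let $\|f\|_{X(\A)}<2r$ and $\si=(1,\dots,1)$. By Lemmas \ref{alg} and \ref{renorm}, $G^{\si,-1/2}=X(\A_\si')$ for an admissible $\A_\si'$ with $\|f\|_{X(\A_\si')}<6r$. The solution is therefore bounded in $G^{\si,-1/2}$, and it exists on $[-T,T]$ by Lemma \ref{smooth}.

On the smooth data in the ball of radius $2r$, the flow is thus bounded, and it is holomorphic on complex lines by Lemma \ref{smooth}. Cauchy's estimate shows that it is Lipschitz on the ball of radius $r$. Its continuous extension is bounded and holomorphic on complex lines, hence holomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $f\in X(\A)$ and $\|f\|_{X_\infty}<r$. Lemma \ref{renorm} and Proposition \ref{local} give a holomorphic extension near $f$, with time $T(3r)$. These extensions agree by density. This proves (i).

Let $f$ be real and $T>0$. By dominated convergence there is $K$ such that \eqref{tail} holds on a bounded neighborhood $V$ of $f$ in $X(\A)$. By Proposition \ref{real}, the real smooth solutions with data in $V$ are bounded in $X_\infty$ by some $r_1$, as long as they exist in $[-T,T]$. By Proposition \ref{local} for $X_\infty$, they exist on the whole interval. Now apply (i) repeatedly with $r=r_1+1$. After each step, the bound $r_1$ passes to all real data in $V$ by continuity. Finitely many steps reach the times $\pm T$, and the composition is analytic.
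\end{proof}

Theorem \ref{main}(i) follows from Theorem \ref{general} and Lemma \ref{alg}.

\begin{proof}[Proof of Corollary \ref{cor}]
The algebra $\W$ is admissible, and $\|e^{i\xi x}\|_{X(\W)}\sim|\xi|^{-1/2}$. If $f$ is periodic, each term in its $X(\W)$ norm contains a bounded number of frequencies. So this norm is equivalent to the $H^{-1/2}$ norm.
\end{proof}

\section{ill-posedness results}

Theorem \ref{main}(ii) is contained in the following statement, where $\si_*=\min_j\si_j$. The idea is that a second frequency turns instabilities of periodic solutions, of the kind studied in \cite{CCT}, into growth of the norm.

\begin{prop}\label{ill}
Let $N\ge2$, $\si\in\R^N$, $a\in\R$ and $r,T>0$. Consider the flow from the real $f\in G^\infty$ with $\|f\|_{G^{\si,a}}\le r$ to $L^\infty([0,T];G^{\si,a})$. Suppose that it is Lipschitz, or that it is bounded and $\sum_j\si_j>0$. Then {\upshape(B)} holds, and
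\begin{equation}\label{range}
-\si_*\le a+1/2\le\si_*/2 .
\end{equation}
\end{prop}

\begin{proof}
We use two standard facts. First, $\al\cdot\Z^N$ is dense in $\R$. So for each $\nu>0$, every point of the hyperplane $\al^\perp$ is within a distance $C_\nu$ of
\[
\Sigma_\nu=\{k\in\Z^N:|\al\cdot k|\le\nu\}.
\]
Second, suppose that a real smooth function $\tilde u$ solves \eqref{KDV} up to an error $F$. By the energy estimate, it differs from the solution with the same data by $O(\sup_t\|F\|_{L^2})$ in $L^2=L^2(\T^N)$. The constant depends only on $T$ and $\|\tilde u'\|_{L^\infty}$. The same holds, with $\|u'\|_{L^\infty}$, for the linearized equation
\begin{equation}\label{lin}
v_t+v'''=6(uv)'.
\end{equation}

\emph{Step 1.} We claim that there is $M$ such that smooth solutions of \eqref{lin} satisfy
\begin{equation}\label{linb}
\|v(T)\|_{G^{0,a}}\le M\|v(0)\|_{G^{0,a}}
\end{equation}
whenever $u$ is a real smooth solution with $\|u(0)\|_{G^{\si,a}}\le r/2$. By linearity, the energy estimate and Fatou's lemma, we may assume that $v(0)$ is a real trigonometric polynomial with $\|v(0)\|_{G^{0,a}}=1$.

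Choose $l_j\in\Z^N$ with $\al\cdot l_j\to0$ and with all coordinates comparable in size to $|l_j|\to\infty$. Then $\om(l_j+k)/\om(l_j)\to1$ for each $k$. Let $u_j$ be the solution with data $u(0)+\tau_j\cos(\al\cdot l_jx)v(0)$. In the Lipschitz case, choose $\tau_j\to0$ with $\tau_j\om(l_j)\to0$. In the bounded case $\om(l_j)\to\infty$, and we choose $\tau_j=r/(2\om(l_j))$. In both cases, for large $j$,
\[
\|u_j(T)-u(T)\|_{G^{\si,a}}\le C\tau_j\om(l_j),
\]
with $C$ independent of $u$ and $v$. The energy estimate gives $u_j-u=\tau_j\cos(\al\cdot l_jx)v+o(\tau_j)$ in $L^2$. So the Fourier coefficient of $(u_j-u)/\tau_j$ at $l_j+k$ tends to $\hat v(k)/2$. Fatou's lemma yields \eqref{linb}.

\emph{Step 2.} The small cnoidal waves $\varphi_s(x-c(s)t)$ with period $2\pi$ and mean zero depend smoothly on $s$. They have the Stokes expansion $\varphi_s=s\cos x+O(s^2)$, $c(s)=-1+\frac32s^2+O(s^4)$. Let $\si_1=\si_*$ and let $n$ be a large positive integer multiple of $|\al_1|$. Put
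\begin{equation}\label{cn}
u=n^2\varphi_s(nx-n^3c(s)t),\qquad\|u(0)\|_{G^{\si,a}}\sim sn^{2+a+\si_*}.
\end{equation}
The solution $v=\p_su$ of \eqref{lin} satisfies
\begin{equation}\label{shear}
\|v(T)\|_{G^{0,a}}\ge(C^{-1}Tn^3s^2-C)\|v(0)\|_{G^{0,a}}.
\end{equation}
If $a+\si_*<-1/2$, the choice $s=n^{-3/2}\log n$ contradicts \eqref{linb}. This proves the first inequality in \eqref{range}.

Next take $s=c_0n^{-2-a-\si_*}$ with $c_0$ small. Then $\|u(t)\|_{X(\W)}\sim sn^{3/2}\le c_0$. By Proposition \ref{local} and Cauchy's estimate, the propagator of \eqref{lin} on $[0,T]$ is bounded in $X(\W)$, uniformly in $n$. The function $1+6tu'$ solves \eqref{lin}. Choose $\xi\in\al\cdot\Z^N$ with $\xi\sim c_1n^{-2}$. Then $e^{i(\xi x+\xi^3t)}(1+6tu')$ solves \eqref{lin} up to an error $O(c_1sn^{5/2})$ in $X(\W)$. At time $T$, its Fourier coefficient at the frequency $n+\xi$ has size $\sim Tsn^3$. If $c_1$ is small, Duhamel's formula shows the same for the exact solution with data $e^{i\xi x}$. So \eqref{linb} gives $n^{1-\si_*}\lec n^{-2a}$, which is the second inequality in \eqref{range}. In particular $\si_*\ge0$.

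\emph{Step 3.} Suppose that $\sum_{j\in S}\si_j\le(\#S-1)/2$ for some $S$ with $\#S\ge2$. By \eqref{shear}, we can fix a wave $u$ as in \eqref{cn}, of large norm, for which $v=\p_su$ violates \eqref{linb}. We shall imitate it by small data.

On $\Z^S$ we have $\om(k)^2\lec\LR k^{\#S-1}$. The first fact above, applied in $\Z^S$, shows that $\sum_{\Sigma_\nu}\om^{-2}=\infty$. Let $\hat\chi_\nu$ be proportional to $\om^{-2}$ on a large finite symmetric subset of $\Sigma_\nu$, zero elsewhere, with sum $1$. Then
\[
\chi_\nu(0)=1,\qquad\|\p^m\chi_\nu\|_{L^\infty}\le\nu^m,\qquad\|\om\hat\chi_\nu\|_{\ell^2}\le\nu .
\]
Let $u^\nu$ be the solution with data $\chi_\nu u(0)$. These data tend to $0$ in $G^{\si,a}$ as $\nu\to0$.

Each $x$ derivative of the data is bounded in $X_\infty$, so Proposition \ref{real} bounds $u^\nu$ in $X_\infty$ on $[0,T]$, uniformly in $\nu$. The local flow of Proposition \ref{local} is bounded, holomorphic and commutes with translations. By Cauchy's estimates, each $x$ derivative of $u^\nu$ is then uniformly bounded in $X_\infty$, hence in $L^\infty$. Bounded solutions of \eqref{KDV} are determined by their data \cite[Theorem 1.2]{CKV}. Applying the Arzel\`a--Ascoli theorem to translates, we conclude that $u^\nu-u$ and its $x$ derivative tend to $0$ uniformly on $[0,T]\times\{\chi_\nu\ge1-2\nu^{1/2}\}$.

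On $\T^N$, the set $\{\chi_\nu\ge1-2\nu^{1/2}\}$ contains a thin tube around the segment $\{\al x:|x|\le\nu^{-1/2}\}$. Take a real bump function in this tube, normalized in $L^2$, whose $x$ derivative is $O(\nu^{1/2})$ in $L^2$. Let $\vartheta_\nu$ be its projection to the frequencies $|\al\cdot k|\le\nu^{1/4}$. The projection changes it by $o(1)$ in $L^2$. It follows that $\vartheta_\nu v$ solves the equation linearized at $u^\nu$ up to an error $o(1)$ in $L^2$. The exact solution $v^\nu$ with the same data therefore satisfies $v^\nu-\vartheta_\nu v\to0$ in $L^2$. Since $v$ is periodic with mean zero,
\[
\|v^\nu(0)\|_{G^{0,a}}\to\|v(0)\|_{G^{0,a}},\qquad\liminf_{\nu\to0}\|v^\nu(T)\|_{G^{0,a}}\ge\|v(T)\|_{G^{0,a}} .
\]
Step 1 applies to $v^\nu$, so $v$ satisfies \eqref{linb}. This contradiction proves (B).
\end{proof}

\end{document}
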